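\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,algorithm,algpseudocode,hyperref}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\epsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\val}{\mathrm{val}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\allowdisplaybreaks

\begin{document}
\title{Submodular Maximization with a Matroid Constraint\\ in a Sublogarithmic Number of Rounds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study non-monotone submodular maximization under a matroid constraint with few adaptive rounds of evaluation queries. The best known algorithms with polylogarithmic adaptivity achieve a $1/e-\eps$ approximation in $O(\log^2 n)$ rounds for fixed $\eps$.

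We obtain a $4/9-\eps$ approximation in $\poly(1/\eps)\cdot\log n/\log\log n$ rounds. This dependence on $n$ is optimal for any constant approximation.

We also characterize the best ratio achievable in $o(\log n)$ rounds. It is a constant $\chi_0\in[4/9,\,0.4705]$ given by a variational formula. For every fixed $\eps$, the ratio $\chi_0-\eps$ is achievable in $O(\log n/\log\log n)$ rounds, and the ratio $\chi_0+\eps$ requires $\Omega(\log n)$ rounds.

The algorithms extend to DR-submodular functions over arbitrary down-closed convex sets, where they are deterministic and need no bound on the gradient.
\end{abstract}

\section{Introduction}

A set function $f$ is submodular if the gain $f(S\cup\{i\})-f(S)$ of an element $i\notin S$ can only decrease as $S$ grows. The continuous counterpart is a \emph{DR-submodular} function, whose gradient can only decrease as the point grows. The multilinear extension of a submodular function is DR-submodular, and a point of a matroid polytope can be rounded without loss. Thus algorithms for the continuous problem give algorithms for the discrete one.

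The \emph{adaptivity} of an algorithm is the number of sequential rounds of queries that it makes, when each round may contain polynomially many queries. Balkanski and Singer~\cite{BS18} introduced this measure. They showed that any constant approximation needs $\Omega(\log n/\log\log n)$ rounds, even for a monotone function and a cardinality constraint. For a matroid constraint, Ene, Nguyen and Vladu~\cite{ENV19} obtained the ratios $1-1/e-\eps$ for monotone functions and $1/e-\eps$ for non-monotone functions in $O(\log^2n/\eps^3)$ rounds. Comparable bounds were obtained in~\cite{BRS19} for the monotone case and in~\cite{CQ19} for both cases. For a cardinality constraint, $1/e-\eps$ is achievable in $O(\log n)$ rounds for fixed $\eps$~\cite{EN20}. Li, Liu and Vondr\'ak~\cite{LLV20} proved lower bounds on the dependence on $\eps$.

Sequential algorithms have since moved well past $1/e$. The ratio $0.401$ of Buchbinder and Feldman~\cite{BF24} was improved to $4/9$ by Aggarwal and Lu~\cite{AL26} and to $2\sqrt3-3$ by Aggarwal and Du~\cite{AD26}. Chen, Gao, Lin, Sun and Zhang~\cite{CGLSZ26} then characterized the optimal ratio for polynomially many queries as a constant $\chi$, which is at most $0.4705$ by~\cite{AL26}. The last three works use online linear optimization, and their bounds on the number of sequential steps are polynomial in $n$.

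This leaves two gaps for parallel algorithms. The number of rounds is roughly the square of the lower bound, and the approximation is far from the sequential one.

\subsection{Our techniques and contributions}

We close the first gap, and we find the best ratio that is compatible with closing it.

The recent sequential algorithms rest on inequalities of the form
\[\alpha f(o)\le f(\tilde x)+\ip{g(x)}{o-x},\]
where $o$ is optimal, $\tilde x\le x$, and $g(x)$ is a combination of gradients. They run online gradient ascent~\cite{Zin03} until the last term is small on average. We use gradient ascent only on a \emph{pool} of coordinates whose indicator vector lies in a constant multiple of the feasible set. There it converges in a number of steps independent of $n$. We keep the other coordinates small, and we use inequalities in which $g$, restricted to them, is the gradient of a potential. They can then be handled by local search. Growing a pool over several phases is an idea from distributed submodular maximization~\cite{BENW16}.

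The local search evaluates gradients at an upper bound on the next point, as in~\cite{ENV19}. Its direction must stay below $\Lambda\mu$, where $\mu$ is a feasible vector and $\Lambda\approx\sqrt{\log n}$. When there is no good direction, we multiply $\mu$ by a factor close to $\Lambda$ on the coordinates where this cap is tight, in the spirit of Clarkson's reweighting~\cite{Cla95}. Over $\Theta(\log n/\log\Lambda)$ such steps, each coordinate is capped only a small fraction of the time, and the analysis drops it from $o$ at those times.

The constant $\chi_0$ describes the best inequality of this restricted form. Its definition and the duality argument behind it adapt the balanced tests of~\cite{CGLSZ26}. The ratio $4/9$ comes from the comparison of~\cite{AL26}, which follows the double greedy analysis~\cite{BFNS15}. For the lower bound we combine symmetry-gap smoothing~\cite{Von13} with nested hidden sets, as in~\cite{BS18,LLV20}. The new ingredient is a minimum of modular functions that reveals one set per round, although the sets shrink only by a constant factor.

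\subsection{Our results}

The constant $\chi_0$ is defined in Section~\ref{sec:prelim}.

\begin{theorem}\label{thm:main}
For every $\eps>0$, there are algorithms for maximizing a DR-submodular function $f:[0,1]^n\to\R_+$ over a down-closed convex set, such as a matroid polytope, with the following guarantees:
\begin{itemize}
\item They are deterministic given oracle access to $f$ and $\nabla f$, and they need no bound on $\nabla f$;
\item The ratio $4/9-\eps$, and the ratio $1-1/e-\eps$ for monotone $f$, are achieved in $\poly(1/\eps)\cdot\frac{\log n}{\log\log n}$ rounds;
\item The ratio $\chi_0-\eps$ is achieved in $O_\eps\big(\frac{\log n}{\log\log n}\big)$ rounds, with $O_\eps(\log^2n)$ evaluations of $f$ and $\nabla f$.
\end{itemize}
\end{theorem}

\begin{theorem}\label{thm:set}
For a non-negative submodular set function given by a value oracle and a matroid constraint, randomized algorithms achieve the ratios of Theorem~\ref{thm:main} in expectation, with the same numbers of rounds and polynomially many queries.
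\end{theorem}

As in~\cite{ENV19}, rounds count queries to the objective and not computations on the constraint. The next theorem shows that the ratio $\chi_0$ cannot be improved with $o(\log n)$ rounds.

\begin{theorem}\label{thm:lower}
For every $\alpha>\chi_0$ there is $c>0$ such that the following holds for infinitely many $n$. No randomized algorithm with at most $c\log n$ rounds and $2^{n^{1/20}}$ value queries achieves ratio $\alpha$ for non-negative submodular maximization under a partition matroid constraint on $n$ elements.
\end{theorem}

Theorems~\ref{thm:set} and~\ref{thm:lower} imply $\chi_0\ge4/9$. Theorem~\ref{thm:main} and~\cite[Theorem~2]{CGLSZ26} imply $\chi_0\le\chi$. Together with~\cite{BS18}, every fixed positive ratio below $\chi_0$ has adaptive complexity $\Theta(\log n/\log\log n)$.

We do not know whether $\chi_0=\chi$. By our results, equality holds exactly when the optimal sequential ratio can be approached in $o(\log n)$ rounds. The dependence on $\eps$ in the last item of Theorem~\ref{thm:main} is not explicit, because that algorithm uses constants obtained from the minimax theorem.

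\section{Preliminaries}\label{sec:prelim}

A continuously differentiable function $f$ on a box is DR-submodular if $\nabla f(x)\ge\nabla f(y)$ whenever $x\le y$. Such a function is concave along non-negative directions and satisfies $f(x\vee y)+f(x\wedge y)\le f(x)+f(y)$. It remains DR-submodular when composed with an affine map whose linear part is non-negative.

The feasible set $P\subseteq[0,1]^n$ is compact, convex and down-closed. The algorithms access it by maximizing linear functions over its intersection with a box. We delete coordinates that vanish on $P$. We let $o$ be an optimal solution and assume $\OPT=f(o)>0$, $n\ge3$ and $\eps\le1/20$. It suffices to prove the guarantees with a loss of $O(\eps)$.

\medskip
{\bf Basic notation.} We write $\circ$ for the coordinate-wise product and $x^+=x\vee0$. For $C\subseteq[n]$, we write $\bar C$ for the complement, $\one_C$ for the indicator vector, $x_C=x\circ\one_C$, and $w(C)=\sum_{i\in C}w_i$. The next lemma is a standard consequence of the greedy lower bound.

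\begin{lemma}\label{lem:perturb}
Let $f:[0,1]^n\to\R_+$ be DR-submodular. If a random point $X$ satisfies $\E(X-o)^+\le\theta(\one-o)$ and $\E(o-X)^+\le\theta'o$, then $\E f(X)\ge(1-\theta-\theta')f(o)$.
\end{lemma}
\begin{proof}
Write $X\vee o=o+(\one-o)\circ Z$, with $Z_i=0$ if $o_i=1$. Order the coordinates so that $\theta\ge\E Z_1\ge\dots\ge\E Z_n$. Let $f_i$ be the value of $f$ after the first $i$ coordinates of $o$ are raised to $1$. By diminishing returns, $f(X\vee o)\ge f_0+\sum_iZ_i(f_i-f_{i-1})$. Taking expectations and summing by parts gives $\E f(X\vee o)\ge(1-\theta)f(o)$. The same argument for $x\mapsto f(\one-x)$ gives $\E f(X\wedge o)\ge(1-\theta')f(o)$. Finally, $f(X)\ge f(X\vee o)+f(X\wedge o)-f(o)$.
\end{proof}

{\bf Capped directions.} Define
\[
\ell=\frac{\ln n}{1+\frac12\ln\ln n},\qquad \Lambda(\xi)=\frac{e\sqrt{\ln n}}{\xi},\qquad \mu^\circ_i=\frac1n\max_{x\in P}x_i .
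\]
Then $\mu^\circ\in P$, every $x\in P$ satisfies $x\le n\mu^\circ$, and $\Lambda(\xi)\le e\ell/\xi$.

\begin{lemma}\label{lem:cap}
\begin{itemize}
\item[(a)] Let $\xi\le1/2$, $T\ge\ell/\xi$, $\mu_1=\mu^\circ$ and $\mu_{t+1}=(1-\xi)\mu_t+\xi d_t$ with $d_t\in P$. For each $i$, we have $d_{t,i}\ge\Lambda(\xi)\mu_{t,i}$ for at most $3\xi T$ indices $t\le T$.
\item[(b)] Let $d$ maximize $\ip cd$ over a convex set $Q$ subject to non-negative upper bounds on some coordinates. If $u\in Q$ vanishes wherever $d$ meets its bound, then $\ip cu\le\ip cd$.
\end{itemize}
\end{lemma}
\begin{proof}
(a) Suppose there are $a$ such indices. Each multiplies $\mu_i$ by at least $e\sqrt{\ln n}$, and every other step multiplies it by at least $e^{-2\xi}$. Since $\mu_{T+1}\le n\mu^\circ$, we get $a(1+\frac12\ln\ln n)\le\ln n+2\xi T$. Thus $a\le\ell+2\xi T$.

(b) The point $d+\lambda(u-d)$ is feasible for small $\lambda>0$.
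\end{proof}

{\bf The constant $\chi_0$.} Fix $k\ge1$ and a rational vector $q\in(0,1)^k$. For $z=(a,b)\in[0,1]^k\times[0,1]^k$, let $\bar z=(p,p)$, where $p_j=q_ja_j+(1-q_j)b_j$. We call $z$ \emph{diagonal} if $a=b$, and we let $z^*=(\one,0)$.

A \emph{test} is a pair of smooth non-negative DR-submodular functions $h(r,z)$, $H(r,z)$ on $[0,\infty)\times[0,1]^{2k}$ with the following properties. Both are independent of $r$ for large $r$, and hence non-decreasing in $r$. The difference $H-h$ is non-increasing in every variable, and $H(0,z^*)>0$. Whenever $z$ is diagonal,
\begin{equation}\label{eq:test}
I_j:=(1-q_j)\,\partial_{a_j}h-q_j\,\partial_{b_j}h=0\quad(j\in[k]),\qquad H-h\le\partial_rh .
\end{equation}
Let $\val(h)=\max\{h(r,p,p):r\le1,\ p\le q\}$, and define
\[\chi_0=\inf\ \frac{\val(h)}{H(0,z^*)},\]
where the infimum is over all $k$, $q$ and tests. Constant functions show that $\chi_0\le1$.

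Informally, $a_j$ and $b_j$ describe the optimal and non-optimal elements among those that the current solution uses to extent $q_j$. The variable $r$ scales the very small coordinates of the solution. The function $H$ is the objective after adding the optimal elements on which the solution is very small. The equations $I_j=0$ are the balance conditions of~\cite{CGLSZ26}.

\section{Reduction to bounded gradients}\label{sec:bounded}

We call $(F,w)$ \emph{bounded} if $F:[0,1+\eps]^n\to\R_+$ is DR-submodular, $w\ge0$, $\nabla F\le w$ everywhere, and $F(0)+\ip wx\le1$ for all $x\in P$. Then $F(x)\le F(0)+\ip wx$ for all $x$, and lowering $x$ to $x'$ loses at most $\ip w{x-x'}$. If $x_i\le1$ for all $i\in S$, then
\begin{equation}\label{eq:neg}
\sum_{i\in S}(-\partial_iF(x))^+\le F(x)/\eps .
\end{equation}
To see this, raise by $\eps$ the coordinates of $S$ with a negative derivative, and use concavity and $F\ge0$. For $B\subseteq[n]$, let $F^B(x)=F(x_{\bar B})$. The pair $(F^B,w)$ is also bounded.

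\begin{algorithm}[ht]
\caption{Reduction to a bounded instance.}\label{alg:bounded}
\begin{algorithmic}[1]
\State $T\gets\lceil3\ell/\eps\rceil$, $\Lambda\gets\Lambda(\eps)$, $b_1\gets0$, $\mu_1\gets\mu^\circ$
\For{$t\gets1$ to $T$}
\State $p_t\gets b_t+\eps\mu_t$ and $c_t\gets\nabla f(p_t)^+$
\State Let $d_t$ maximize $\ip{c_t}d$ over $d\in P$, $d\le\Lambda\mu_t$, with $d_{t,i}=0$ when $c_{t,i}=0$
\State $U_t\gets\{i:d_{t,i}<\Lambda\mu_{t,i}\}$
\State $b_{t+1}\gets b_t+\eps d_t/T$ and $\mu_{t+1}\gets(1-\eps)\mu_t+\eps d_t$
\EndFor
\State \Return $F(x)=\frac1T\sum_tf\big(p_t+(1-3\eps)x_{U_t}\big)$ and $w=\frac1T\sum_t(c_t)_{U_t}$
\end{algorithmic}
\end{algorithm}

\begin{lemma}\label{lem:bounded}
Let $F,w$ be the output of Algorithm~\ref{alg:bounded}, and let $W=F(0)+\max_{x\in P}\ip wx$. Then $F(o)\ge(1-8\eps)\OPT$, $W\le2\OPT/\eps$, and $(F/W,w/W)$ is bounded. From any $x\in P$, one round yields $x'\in P$ with $f(x')\ge F(x)$.
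\end{lemma}
\begin{proof}
We have $b_t\in\eps P$ and $p_t\in2\eps P$. So $F$ is defined on $[0,1+\eps]^n$, and for $x\in P$ it is an average of values of $f$ at feasible points. This gives the last claim and $F(0)\le\OPT$. Diminishing returns gives $\nabla F\le w$.

Since $T\ge\Lambda$, we have $b_{t+1}\le p_t$, and hence $f(b_{t+1})-f(b_t)\ge\frac\eps T\ip{c_t}{d_t}$. By Lemma~\ref{lem:cap}(b), every $x\in P$ satisfies
\[\ip wx\le\frac1T\sum_t\ip{c_t}{d_t}\le\frac{f(b_{T+1})}\eps\le\frac\OPT\eps .\]
By Lemma~\ref{lem:cap}(a), each coordinate is missing from at most a $3\eps$ fraction of the sets $U_t$. For uniformly random $t$, the point $p_t+(1-3\eps)o_{U_t}$ therefore satisfies Lemma~\ref{lem:perturb} with $\theta=2\eps$ and $\theta'=6\eps$.
\end{proof}

An evaluation of $F$ or $\nabla F$ takes one round of $O(\ell/\eps)$ evaluations, and $F$ is monotone if $f$ is. From now on we divide by $W$, so that $(F,w)$ is bounded. An additive error of $O(\eps^2)$ then costs $O(\eps)\OPT$.

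\section{Maximization with a certificate}\label{sec:alg}

We first specify the inequalities that the algorithm can use. Let $\kappa\ge1$ and $\alpha\le1$. An \emph{$(\alpha,\kappa)$-certificate} consists of parameters and a rule. The parameters do not depend on $n$. They are $A,K\ge1$ and $\rho,\delta\in(0,1]$ with $K\delta\le\eps$, and pairs $(\beta_l,t_l)$, $l\in[N]$, with $\beta_l\ge0$, $\sum_l\beta_l\le A$ and $\rho\le t_l\le K$. The rule receives
\begin{itemize}
\item a bounded pair $(F,w)$ and a set $C$ with $\one_C\in\kappa P$;
\item a vector $y$ supported on $C$, with $\eps/\kappa\le y_i\le1-\eps$ for $i\in C$;
\item a vector $v\in2P$ supported on $\bar C$, with $v\le\delta\one$.
\end{itemize}
It specifies points $0\le z_l\le\one_C$ that depend only on $C$ and $y$. Write
\[
S_l(v)=\frac{F(z_l+t_lv)-F(z_l+(t_l-\rho)v)}\rho,\qquad
\Delta_l(u,v)=\ip{\nabla F(z_l+t_lv)}{u_{\bar C}}-S_l(v).
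\]
After one round of queries, the rule returns a point $0\le\tilde x\le y+v$ and a vector $g$ supported on $C$ such that
\begin{align}
|g_i|&\le A\max\{w_i,\,-\partial_iF(\one_C+Kv)\}&&\text{for }i\in C,\label{eq:C1}\\
\alpha F(u)&\le F(\tilde x)+\ip g{u-y}+\sum_{l=1}^N\beta_l\Delta_l(u,v)+\eps^2&&\text{for }u\in P,\ u\le(1-\eps)\one .\label{eq:C2}
\end{align}
In this section we assume that an $(\alpha,\kappa)$-certificate exists for every $\kappa$.

\medskip
{\bf High level overview of the approach.}
The algorithm runs $\lceil\eps^{-2}\rceil$ \emph{phases}, starting from $C=\emptyset$ and $\kappa=1$, and it returns the best candidate that it has recorded. Algorithm~\ref{alg:phase} shows one phase. Each \emph{epoch} of a phase performs one step of gradient ascent on the pool $C$, which controls the term $\ip g{u-y}$. Within an epoch, local search controls the terms $\Delta_l$. The ascent needs $|g_i|$ to be comparable to $w_i$, so the local search also \emph{prunes} pool coordinates whose derivative is very negative. A single potential pays for pruning and for moving.

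Fix a phase and its certificate. Let $R=(1+2\kappa+2K)/\eps$, and let $\Gamma=\lceil\max\{R,A,1/\rho,1/\delta\}\rceil$. Note that $\Gamma\ge100$. Set
\begin{gather*}
\xi=\Gamma^{-3},\quad L=\Gamma^{12},\quad \eta=\Gamma^{-40},\quad \gamma=\Gamma^{-45},\quad E=\Gamma^{44},\\
T=\lceil\ell/\xi\rceil,\quad \Lambda=\Lambda(\xi),\quad \sigma=\gamma/\Lambda .
\end{gather*}
We add to the certificate an index $l=0$, with $\beta_0=\xi$, $t_0=K$ and $z_0=(1+\eps)\one_C$. We work in the set
\[Q=(\eps/\kappa)\one_C+(1-2\eps)P\subseteq P\]
and compare with $\hat o=(\eps/\kappa)\one_C+(1-2\eps)o\in Q$. Points of $Q$ are at most $(1-\eps)\one$, and they stay in $Q$ when coordinates outside $C$ are lowered. Lemma~\ref{lem:perturb} gives $F(\hat o)\ge(1-3\eps)F(o)$. In this section $\|x\|^2=\sum_{i\in C}w_ix_i^2$, and $S_l$ and $\Delta_l$ refer to the current function $F^B$.

\begin{algorithm}[ht]
\caption{One phase, with pool $C$ and $\one_C\in\kappa P$.}\label{alg:phase}
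\begin{algorithmic}[1]
\State $y\gets(\eps/\kappa)\one_C$, $\bar g\gets0$
\For{$j\gets1$ to $E$}\Comment{epoch}
\State $x\gets y$, $v\gets0$, $B\gets\emptyset$, $\mu\gets\mu^\circ$, and let $z_1,\dots,z_N$ be the points for $y$
\While{this epoch has had fewer than $T$ quiet iterations}
\State $\hat v\gets v+\gamma\mu_{\bar C}$
\State $B'\gets\{i\in C:\partial_iF^B(\one_C+K\hat v)<-Lw_i\}$, $m\gets-\sum_{i\in B'}\partial_iF^B(\one_C+K\hat v)$
\State $c\gets\bar g-w\circ(x-y)/\eta+\sum_{l=0}^N\beta_l\,\nabla F^B(z_l+t_l\hat v)_{\bar C}$
\State Let $d$ maximize $\ip cd$ over $d\in Q$ with $d_i\le\min\{\delta/2,\Lambda\mu_i\}$ for $i\notin C$
\If{$m>\xi$}\Comment{prune}
\State $B\gets B\cup B'$
\ElsIf{$\ip c{d-x}-\sum_{l=0}^N\beta_lS_l(\hat v)>\xi$}\Comment{move}
\State $x\gets(1-\sigma)x+\sigma d_C$, $v\gets(1-\sigma)v+\sigma d_{\bar C}$
\Else\Comment{quiet}
\State Apply the certificate to $F^B,y,\hat v$ to get $\tilde x$ and $g$
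\State Record the candidate $(\tilde x\wedge(x+v))_{\bar B}$
\State Let $\hat g$ be $g$ with each $g_i$ clipped to $[-ALw_i,ALw_i]$
\State $\mu\gets(1-\xi)\mu+\xi d$
\EndIf
\EndWhile
\State Let $y$ and $\bar g$ be the averages of $x$ and $\hat g$ over the quiet iterations of this epoch
\EndFor
\State $C'\gets C\cup\{i\notin C:d_i=\delta/2$ in more than an $\eps^2$ fraction of all quiet iterations$\}$
\State \Return the pool $C'$ and $\kappa'=\kappa+2/(\delta\eps^2)$
\end{algorithmic}
\end{algorithm}

The algorithm maintains $x+v\in Q$, $y\in Q$ and $v\le(\delta/2)\one$. Hence the candidates are feasible, and $y,\hat v$ are valid inputs to the certificate. The vector $\one_{C'\setminus C}$ is at most $2/(\delta\eps^2)$ times an average of vectors $d\in P$, so $\one_{C'}\in\kappa'P$.

At all points below $z_0+K\hat v$, the value of $F^B$ is at most $\eps R$. By~\eqref{eq:neg}, at such points $|\ip{\nabla F^B}{e}|\le R$ for every $e\in2P$ that is supported on $\bar C$ and satisfies $e\le\one$. In particular, $|S_l|\le R$, and replacing $v$ by $\hat v$ changes $F^B(z_l+tv)$ by at most $K\gamma R$ when $t\le K$. Since $w(C)\le\kappa$, the Cauchy--Schwarz inequality gives, for every $e$,
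\begin{equation}\label{eq:dual}
|\ip{\bar g}e|\le AL\sqrt\kappa\,\|e\|\le\Gamma^{14}\|e\| .
\end{equation}

\medskip
{\bf Analysis of the approximation guarantee.}
Within an epoch, consider the potential
\[
\Theta=\sum_{l=0}^N\frac{\beta_l}{t_l}F^B(z_l+t_lv)+\ip{\bar g}{x-y}-\frac{\|x-y\|^2}{2\eta}.
\]

\begin{lemma}\label{lem:potential}
A move increases $\Theta$ by at least $\sigma\xi/2$, and a prune increases it by at least $m\Gamma^{-5}/2$. Throughout the epoch, $0\le\Theta\le3\Gamma^3$, $\|x-y\|\le\Gamma^{-18}$ and $w(B)\le\xi$.
\end{lemma}
\begin{proof}
Consider a move, and let $v'$ be the new value of $v$. Since $\sigma\Lambda=\gamma$, we have $v'\le\hat v$. By diminishing returns, and by concavity along $v$ together with $\sigma t_l\le\rho$,
\begin{align*}
F^B(z_l+t_lv')-F^B(z_l+t_l(1-\sigma)v)&\ge\sigma t_l\ip{\nabla F^B(z_l+t_l\hat v)}{d_{\bar C}},\\
F^B(z_l+t_lv)-F^B(z_l+t_l(1-\sigma)v)&\le\sigma t_lS_l(v)\le\sigma t_l\big(S_l(\hat v)+2K\gamma R/\rho\big).
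\end{align*}
The last two terms of $\Theta$ change by $\sigma\ip c{d_C-x}-\sigma^2\|d-x\|^2/(2\eta)$, and $\|d-x\|^2\le2$. So $\Theta$ increases by at least $\sigma(\xi-4\Gamma^4\gamma-\sigma/\eta)\ge\sigma\xi/2$.

Consider a prune. We have $w(B')\le m/L$. Start at $z_0+K\hat v$ and lower the coordinates of $B'$ from $1+\eps$ to $1$. The gradient on this segment is at most $\nabla F^B(\one_C+K\hat v)$, so $F^B$ gains at least $\eps m$. Lowering them further to $0$ loses at most $w(B')$. For $l\ge1$, the value $F^B(z_l+t_lv)$ loses at most $w(B')$. Using $m>\xi$, we find that $\Theta$ increases by at least
\[\frac\xi K\Big(\eps m-\frac mL-2K\gamma R\Big)-\frac{Am}{\rho L}\ge\frac{m\Gamma^{-5}}2 .\]

Initially $\Theta\ge0$, and quiet iterations do not change it. The sum in $\Theta$ is at most $2\Gamma^3$. By~\eqref{eq:dual}, $\ip{\bar g}{x-y}\le\eta\Gamma^{28}+\|x-y\|^2/(4\eta)$. Thus $0\le\Theta\le3\Gamma^3-\|x-y\|^2/(4\eta)$, which gives the bound on $\|x-y\|$. The values $m$ of all prunes sum to at most $6\Gamma^8$, so $w(B)\le6\Gamma^8/L\le\xi$.
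\end{proof}

\begin{lemma}\label{lem:phase}
The best value $V$ of a candidate recorded in the phase satisfies
\[V\ge\alpha F(\hat o)-\ip w{o_{C'\setminus C}}-O(\eps^2).\]
\end{lemma}
\begin{proof}
Consider a quiet iteration. Let $u$ be $\hat o$ with the coordinates at which $d$ meets its cap set to zero. Then $u\in Q$ and $u_C=\hat o_C$. Lemma~\ref{lem:cap}(b) gives $\ip cu\le\ip cd$. Since the iteration is not a move,
\[\sum_{l=0}^N\beta_l\Delta_l(u,\hat v)+\ip{\bar g-w\circ(x-y)/\eta}{\hat o-x}\le\xi .\]
We have $\beta_0\Delta_0\ge-2R\xi$, and $2\ip{w\circ(x-y)}{\hat o-x}\le\|\hat o-y\|^2-\|\hat o-x\|^2$. Since the iteration is not a prune, \eqref{eq:C1} gives $\sum_i|g_i-\hat g_i|\le Am\le A\xi$. The recorded candidate has value at least
\[F^B(\tilde x)-\sqrt\kappa\,\|x-y\|-\gamma\ge F^B(\tilde x)-\xi.\]
Substituting these bounds in~\eqref{eq:C2}, and using $\Gamma\xi\le\eps^2$, we obtain
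\begin{equation}\label{eq:quiet}
\alpha F^B(u)\le V+\ip{\hat g}{\hat o-y}-\ip{\bar g}{\hat o-x}+\frac{\|\hat o-y\|^2-\|\hat o-x\|^2}{2\eta}+O(\eps^2).
\end{equation}

We average~\eqref{eq:quiet} over all quiet iterations of the phase. Let $y_j,\bar g_j$ be the values at the start of epoch $j$. By convexity, the average of $\|\hat o-x\|^2$ in epoch $j$ is at least $\|\hat o-y_{j+1}\|^2$. So the fractions telescope and contribute at most $1/(\eta E)\le\xi$. Since $\bar g_1=0$, the two inner products contribute
\[
\frac1E\Big(\ip{\bar g_{E+1}}{\hat o-y_E}+\sum_{j=2}^E\ip{\bar g_j}{y_{j+1}-y_{j-1}}\Big)\le\frac{2AL}E+2\Gamma^{14}\Gamma^{-18}\le\xi ,
\]
by~\eqref{eq:dual} and Lemma~\ref{lem:potential}.

On the left, $F^B(u)\ge F(\hat o)-w(B)-\ip w{\hat o-u}$. A coordinate meets the cap $\Lambda\mu_i$ in at most a $3\xi$ fraction of the quiet iterations, by Lemma~\ref{lem:cap}(a). A coordinate outside $C'$ meets the cap $\delta/2$ in at most an $\eps^2$ fraction. Since $\ip w{\hat o}\le1$, the average of $\ip w{\hat o-u}$ is at most $3\xi+\eps^2+\ip w{o_{C'\setminus C}}$.
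\end{proof}

The sets $C'\setminus C$ of different phases are disjoint, and $\ip wo\le1$. So some phase has $\ip w{o_{C'\setminus C}}\le\eps^2$. By Lemmas~\ref{lem:bounded} and~\ref{lem:phase}, the algorithm achieves ratio $\alpha-O(\eps)$ for $f$.

\medskip
{\bf Analysis of the number of iterations.}

\begin{lemma}\label{lem:rounds}
A phase takes $\Gamma^{O(1)}\ell$ rounds.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:potential}, an epoch has at most $6\Gamma^8/\xi$ prunes and $6\Gamma^3/(\sigma\xi)=6\Gamma^{51}\Lambda$ moves. It has $T$ quiet iterations. Both $T$ and $\Lambda$ are $O(\Gamma^3\ell)$. There are $\Gamma^{44}$ epochs, and each iteration takes $O(1)$ rounds.
\end{proof}

The values of $\kappa$ and $\Gamma$ in all phases depend only on $\eps$. If $A,K,1/\rho,1/\delta$ are $\poly(1/\eps)$ regardless of $\kappa$, then $\kappa$ and $\Gamma$ are $\poly(1/\eps)$ as well. To prove Theorem~\ref{thm:main}, it remains to construct the certificates.

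\section{Constructing the certificates}

{\bf Two explicit certificates.}
On the pool, the first certificate is the comparison of Aggarwal and Lu~\cite{AL26}. We prove the form that we need.

\begin{lemma}\label{lem:49}
For every $\kappa$ there is a $(4/9,\kappa)$-certificate with $A=K=\rho=1$ and $\delta=\eps^3$.
\end{lemma}
\begin{proof}
Take $N=1$, $\beta_1=4/9$, $t_1=1$ and $z_1=0$. Concavity on the segment from $u$ to $u+v/\eps^2$ gives $F(u+v)\ge(1-\eps^2)F(u)$. Hence
\begin{equation}\label{eq:small}
F(u)-\eps^2\le F(u_C+v)+\ip{\nabla F(v)}{u_{\bar C}}\le F(u_C+v)+F(v)+\Delta_1(u,v).
\end{equation}
Number $C$ as $1,\dots,s$ so that $\theta_i=y_i(1-y_i)$ is non-decreasing. Let $p_i=y_i/(1+y_i)$ and $\tilde x=p+v$. Consider points that equal $v$ on $\bar C$ and $p$ on the first $i$ coordinates of $C$. Let $X_i$, $O_i$ and $Y_i$ be the values of $F$ when the remaining coordinates of $C$ are $0$, $u$ and $1$, respectively. Then $X_s=O_s=Y_s=F(\tilde x)$. Put
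\[a_i=\frac{X_i-X_{i-1}}{p_i},\qquad b_i=\frac{Y_{i-1}-Y_i}{1-p_i},\qquad g'_i=(1-p_i)a_i+p_ib_i .\]
The $i$-th partial derivative $\pi_i$ at the point defining $O_i$ satisfies $b_i\le\pi_i\le a_i$. By concavity in coordinate $i$,
\begin{align*}
O_{i-1}-O_i\le(u_i-p_i)\pi_i&\le u_i(1-p_i)a_i-(1-u_i)p_ib_i\\
&=g'_i(u_i-y_i)+(X_i-X_{i-1})+\theta_i(Y_i-Y_{i-1}).
\end{align*}
Summation by parts gives $\sum_i\theta_i(Y_i-Y_{i-1})\le Y_s/4$. Thus
\[F(u_C+v)\le\tfrac94F(\tilde x)-F(v)+\ip{g'}{u-y}.\]
With~\eqref{eq:small}, this proves~\eqref{eq:C2} for $g=\frac49g'$. Both $a_i$ and $b_i$ lie in $[\partial_iF(\one_C+v),\,w_i]$, which proves~\eqref{eq:C1}.
\end{proof}

The second certificate uses the exponential weights of continuous greedy and non-oblivious local search~\cite{FW14}. It applies to monotone $F$, and then each $F^B$ is monotone too.

\begin{lemma}\label{lem:mono}
For monotone functions, there is a $(1-1/e,\kappa)$-certificate with $A=K=1$, $\delta=\eps$ and $1/\rho=N=\lceil\eps^{-2}\rceil$.
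\end{lemma}
\begin{proof}
Let $\tilde x=y+v$, $t_l=l\rho$, $z_l=t_ly$, $\beta_l=\rho(1+\rho)^{l-1-N}$ and $g=\sum_l\beta_l\nabla F(t_l\tilde x)_C$. Then~\eqref{eq:C1} holds. Write $\phi_l=F(l\rho\tilde x)$. Monotonicity gives $F(u)\le\phi_l+\ip{\nabla F(t_l\tilde x)}u$. Diminishing returns gives $\ip{\nabla F(t_l\tilde x)}y+S_l(v)\le(\phi_l-\phi_{l-1})/\rho$. Therefore
\[F(u)\le\frac{(1+\rho)\phi_l-\phi_{l-1}}\rho+\ip{\nabla F(t_l\tilde x)_C}{u-y}+\Delta_l(u,v).\]
Multiply by $\beta_l$ and sum. The first terms telescope to at most $F(\tilde x)$, and $\sum_l\beta_l\ge1-1/e-\rho$.
\end{proof}

{\bf The optimal certificate.}
Fix $k$, $q$ and $M\ge1$, and let $K=1+\lceil4/\eps^2\rceil$. Let $\mathcal H_\eta$ be the convex set of pairs $(h,H)$ of non-negative DR-submodular functions on $[0,K]\times[0,1]^{2k}$ such that
\begin{itemize}
\item their values and partial derivatives have absolute value at most $M$;
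\item $H-h$ is non-increasing and at most $1$;
\item $\partial_rh\ge-\eta$ and $\partial_rH\ge-\eta$.
\end{itemize}
For an integer $1/\rho$, the \emph{grid} consists of the points $(r,p,p)$ with $r\ge\rho$ whose coordinates are multiples of $\rho$. A grid point is \emph{feasible} if $r\le1$ and $p\le q$. At grid points, define $I_j$ as in~\eqref{eq:test}, and let
\[I_0(r,z)=H(r,z)-h(r,z)-\frac{h(r,z)-h(r-\rho,z)}\rho .\]
The \emph{discrepancy} of $(h,H)$ is the maximum of $I_0,|I_1|,\dots,|I_k|$ over the grid. A pair with small discrepancy can be repaired into a test. This gives the next lemma, which we prove in Appendix~\ref{app:smooth}.

\begin{lemma}\label{lem:repair}
There are $\eta,\rho>0$ such that every $(h,H)\in\mathcal H_\eta$ with discrepancy at most $\eta$ satisfies $\chi_0H(0,z^*)\le\max h+\eps^2$, where the maximum is over feasible grid points.
\end{lemma}

\begin{lemma}\label{lem:opt}
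For every $\kappa$ there is a $(\chi_0,\kappa)$-certificate whose rule makes $O_{\eps,\kappa}(1)$ queries.
\end{lemma}
\begin{proof}
Let $k=\lceil\kappa/\eps^2\rceil$, $q_j=j/(k+1)$ and $M=(2+\kappa+2K)/\eps$. Take $\eta\le1$ and $\rho$ from Lemma~\ref{lem:repair}. Let $A=M/\eta$ and $\delta=\min\{\eta/M,\eps/K\}$.

For every pair in $\mathcal H_\eta$, the quantity $\chi_0H(0,z^*)-\eps^2$ is at most $\max h$ plus $A$ times the discrepancy. This follows from Lemma~\ref{lem:repair} if the discrepancy is at most $\eta$, and from $H\le M$ otherwise. This upper bound is a maximum of finitely many linear functionals of $(h,H)$, and $\mathcal H_\eta$ is convex. By the minimax theorem, one convex combination of the functionals works for all pairs. Index the grid points by $l$. We obtain $\beta_l\ge0$ and $\beta_{l,j}\in\R$, with total absolute value at most $A$, such that all pairs in $\mathcal H_\eta$ satisfy
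\begin{equation}\label{eq:minimax}
\chi_0H(0,z^*)\le\max h+\sum_l\beta_lI_0(l)+\sum_{l}\sum_{j=1}^k\beta_{l,j}I_j(l)+\eps^2 .
\end{equation}

Now consider an input to the rule and a comparator $u$. For $i\in C$, let $j(i)$ be the least $j$ with $q_j\ge y_i$. Then $1-\eps\le y_i/q_{j(i)}\le1$. Define a vector $Z(a,b)$ supported on $C$ and two functions by
\begin{gather*}
Z(a,b)_i=a_{j(i)}u_i+b_{j(i)}\big(y_i/q_{j(i)}-u_i\big),\\
h(r,z)=F(Z(z)+rv),\qquad H(r,z)=F(Z(z)+rv+u_{\bar C}).
\end{gather*}
All coefficients are non-negative and all arguments lie in $[0,1]^n$, so $h$ and $H$ are DR-submodular. The difference $H-h$ is non-increasing and at most $\ip wu\le1$. The values are at most $\eps M$. By $\nabla F\le w$ and~\eqref{eq:neg}, the derivatives are bounded by $M$, and the derivatives in $r$ are at least $-\delta M$. Thus $(h,H)\in\mathcal H_\eta$, and $H(0,z^*)=F(u)$.

For the grid point $l=(r,p,p)$, let $t_l=r$ and $z_l=Z(p,p)$. The point $z_l$ does not depend on $u$. Concavity and the chain rule give
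\[I_0(l)\le\Delta_l(u,v),\qquad I_j(l)=\sum_{i:\,j(i)=j}(u_i-y_i)\,\partial_iF(z_l+t_lv).\]
Let $g_i=\sum_l\beta_{l,j(i)}\partial_iF(z_l+t_lv)$, which satisfies~\eqref{eq:C1}. Let $\tilde x$ be the best point $z_l+t_lv$ over feasible $l$. Then $\tilde x\le y+v$, and~\eqref{eq:minimax} implies~\eqref{eq:C2}.
\end{proof}

Theorem~\ref{thm:main} follows from Section~\ref{sec:alg} and Lemmas~\ref{lem:49}, \ref{lem:mono} and~\ref{lem:opt}. With the last certificate, each round makes $O_\eps(1)$ evaluations of $F$ and $\nabla F$, so there are $O_\eps(\ell^2)$ evaluations of $f$ and $\nabla f$ in total. Theorem~\ref{thm:set} is proved in Appendix~\ref{app:set}.

\section{The lower bound}\label{sec:lower}

In this section we prove Theorem~\ref{thm:lower}. Choose a test and a small $\eps>0$ such that $H(0,z^*)>\eps$ and
\begin{equation}\label{eq:choice}
\val(h)+2\eps<\alpha\,(H(0,z^*)-\eps).
\end{equation}

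{\bf High level overview of the approach.}
We first merge $h$ and $H$ into one function $J$, with a new variable $s$ for the fraction of a hidden set $O$ that a query contains. This function hides $O$ as long as $s$ is small. Dense queries would still find $O$. To defeat them, we place $O$ at the end of a chain of nested sets, and we arrange that a dense query sees only a modular function that reveals the next set in the chain.

The next lemma is proved in Appendix~\ref{app:smooth}. For a function that is not differentiable, DR-submodularity means that increments along each coordinate are non-increasing in the point.

\begin{lemma}\label{lem:flatten}
There are $\tau>0$ and a bounded Lipschitz non-negative DR-submodular function $J(s,r,z)$ on $[0,1]\times[0,\infty)\times[0,1]^{2k}$ such that
\begin{itemize}
\item[(a)] $J$ is non-decreasing in $r$, and $J(1,0,z^*)\ge H(0,z^*)-\eps$;
\item[(b)] if $s\le\tau$ and $\|a-b\|_\infty\le\tau$, then $J(s,r,z)=\bar J(r+s,\bar z)$ for a function $\bar J$ with $0\le\bar J\le h+\eps$.
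\end{itemize}
\end{lemma}

{\bf The instance.}
Let $m$ be a large multiple of the denominators of $q$. Take disjoint blocks $E_1,\dots,E_k$ of size $m$, with union $Z$, and a further block $U_0$. A set is independent if it has at most $q_jm$ elements in each $E_j$ and at most $m$ elements in $U_0$. We will choose hidden sets $A_j\subseteq E_j$ of size $q_jm$ and $O\subseteq U_0$ of size $m$. For a set $S$, let $J(S)$ be the value of $J$ at
\[
s=\frac{|S\cap O|}m,\qquad r=\frac{|S\cap(U_0\setminus O)|}m,\qquad a_j=\frac{|S\cap A_j|}{q_jm},\qquad b_j=\frac{|S\cap(E_j\setminus A_j)|}{(1-q_j)m}.
\]
Let $\bar J(S)=\bar J(r+s,\bar z)$, which does not depend on the hidden sets. The set function $J$ is submodular. Choose a constant $M$ such that $J\le M$ and all its marginal values are at least $-M/m$. Elements of $U_0\setminus O$ have non-negative marginal values.

Choose a constant $\theta\le\eps\tau/(4M)$ such that $1/\theta\ge2$ is an integer, and let $T=\lfloor\log m/\log(1/\theta)\rfloor$. Choose the sets $A_j$ and a chain $U_0\supset U_1\supset\dots\supset U_T\supset O$ independently and uniformly at random, with $|U_i|=m^2\theta^{i-T}$. Then $m^2\le n\le2m^3$ and $T=\Omega(\log n)$. For $0\le i<T$, let
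\begin{align*}
\pi_i(S)&=\eps|S\cap U_i|+M|S\cap U_{i+1}|-M|U_{i+1}|-i\,m^{7/4},\\
\phi_i(S)&=M(k+1)-\big(M|S\cap Z|+\pi_i(S)\big)/m .
\end{align*}
The objective is
\[f(S)=\eps|S\cap U_0|/m+\min\{J(S),\phi_0(S),\dots,\phi_{T-1}(S)\}.\]
Note that $\pi_i(S)\le0$ implies $\phi_i(S)\ge M\ge J(S)$.

\begin{lemma}\label{lem:valid}
The function $f$ is non-negative and submodular. On independent sets, $f(S)=\eps|S\cap U_0|/m+J(S)$.
\end{lemma}
\begin{proof}
Since $\pi_i(S)\le\eps|S\cap U_0|$, we have $\eps|S\cap U_0|/m+\phi_i(S)\ge M$. So $f\ge0$. For independent $S$, we have $\pi_i(S)\le(\eps+M)m-Mm^2<0$, which gives the last claim.

If $g_1,g_2$ are submodular and $g_1-g_2$ is non-decreasing, then $\min\{g_1,g_2\}$ is submodular. Indeed, the only case to check is when $g_1$ attains the minimum at $S$ and $g_2$ attains it at $S'$. Then
\[g_1(S)+g_2(S')\ge g_2(S\cup S')+g_2(S\cap S')+(g_1-g_2)(S)\ge g_2(S\cup S')+g_1(S\cap S').\]
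Each $\phi_i$ is modular. The differences $J-\phi_i$, and $\phi_{i'}-\phi_i$ for $i'>i$, are non-decreasing. So $\min\{J,\phi_{T-1},\dots,\phi_{i+1}\}-\phi_i$ is non-decreasing, and we conclude by downward induction on $i$.
\end{proof}

{\bf Analysis of the number of rounds.}
For $j<T$, let
\[f_j(S)=\eps|S\cap U_0|/m+\min\{\bar J(S),\phi_0(S),\dots,\phi_j(S)\}.\]
Among the hidden sets, $f_j$ depends only on $U_1,\dots,U_{j+1}$.

\begin{lemma}\label{lem:hide}
Fix $j<T$, the sets $U_1,\dots,U_j$ and a query $S$. Then $f(S)=f_j(S)$ with probability $1-\exp(-\Omega(m^{1/5}))$.
\end{lemma}
\begin{proof}
Let $t=|S\cap U_j|/|U_j|$. We use Hoeffding's inequality for sampling without replacement. With the stated probability, $|s-t|\le\tau/2$, $\|a-b\|_\infty\le\tau$, and $|S\cap U_i|$ is within $m^{8/5}$ of $t|U_i|$ for all $i>j$. Put $x=t(\eps+M\theta)-M\theta$. For $i\ge j$,
\[\pi_i(S)=x|U_i|-i\,m^{7/4}\pm O(m^{8/5}).\]
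If $x\ge0$, then $\phi_i(S)>\phi_j(S)$ for all $i>j$. If $x<0$, then $\pi_i(S)<0$ and $\phi_i(S)\ge J(S)$ for all $i>j$. In both cases, the terms with $i>j$ can be dropped from the minimum.

If $t\le\tau/2$, then $J(S)=\bar J(S)$ by Lemma~\ref{lem:flatten}(b). Otherwise $x\ge\eps\tau/4$, so $\pi_j(S)=\Omega(m^2)$ and $\phi_j(S)<0\le\min\{J(S),\bar J(S)\}$. In both cases, $J(S)$ can be replaced by $\bar J(S)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Fix the random bits of an algorithm with at most $T$ rounds. Simulate it, answering the queries of round $j+1$ with $f_j$. The simulated queries of round $j+1$ depend only on $U_1,\dots,U_j$. By Lemma~\ref{lem:hide} and a union bound, the simulation agrees with the real run with probability $1-o(1)$.

The simulated output $S$ depends only on $U_1,\dots,U_T$. If it is independent, it contains at most a $1/m$ fraction of $U_T$. So $s\le\tau$ and $\|a-b\|_\infty\le\tau$ with probability $1-o(1)$. In that case, Lemmas~\ref{lem:flatten} and~\ref{lem:valid} give $f(S)\le\val(h)+2\eps$. Independent sets have value at most $M+\eps$, so the expected value of the real output is at most $\val(h)+2\eps+o(1)$.

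The set $O\cup A_1\cup\dots\cup A_k$ is independent and has value at least $H(0,z^*)-\eps$. By~\eqref{eq:choice}, the ratio is below $\alpha$ for some choice of the hidden sets.
\end{proof}

\appendix

\section{Set functions}\label{app:set}

\begin{proof}[Proof of Theorem~\ref{thm:set}]
Delete the loops of the matroid. We run the algorithm on the multilinear extension over the matroid polytope. We then apply randomized pipage rounding~\cite{CCPV11,Von13}, which makes no queries to the objective and returns an independent set whose expected value is at least the fractional value.

Let $M_0$ be the largest value of a set of size at most one. Then $M_0\le\OPT$, and all values of the set function lie in $[0,nM_0]$. Let $\Gamma$ be its largest value over the phases, and let $\iota=M_0/(n\Gamma^{100})$. With polynomially many samples, and no extra rounds, we estimate every requested value and partial derivative to within $\iota$. With probability at least $1-\eps$, all estimates are this accurate. We check that the analysis tolerates these errors.

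In Algorithm~\ref{alg:bounded}, add $\iota$ to each estimated derivative before taking the positive part, and add $\iota$ to the estimate of $F(0)$. Then $\nabla F\le w$ still holds, and $(F/W,w/W)$ is bounded. The bound on $\ip wx$ increases by at most $2n\iota$. Since $W\ge\OPT/2$, the error in each normalized estimate is at most $2/(n\Gamma^{100})$.

In Algorithm~\ref{alg:phase}, estimates enter through $m$, $c$, $S_l$, $g$ and the choice of the best points. The errors in these quantities, measured in $\ell_1$ for vectors, are at most $\Gamma^{-90}$. The inequality $w(B')\le m/L$ holds exactly for the estimated $m$, and the bound $|\hat g_i|\le ALw_i$ holds by clipping. The gain of a prune changes by at most $\Gamma^{-90}$, and the gain of a move by at most $2\sigma\Gamma^{-90}$. Both fit in the slack of Lemma~\ref{lem:potential}. The error in~\eqref{eq:quiet} grows by $O(\Gamma^{-80})$. So the guarantees are unchanged. If some estimate fails, we stop when the round bound is reached.
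\end{proof}

\section{Proofs of Lemmas~\ref{lem:repair} and~\ref{lem:flatten}}\label{app:smooth}

Both proofs correct small errors by adding a multiple of
\[\Psi_K(r,z)=2-\exp\Big(-\vartheta(r)-\sum_jp_j\Big),\qquad\bar z=(p,p).\]
Here $\vartheta$ is smooth, concave and non-decreasing, equals $r$ for $r\le K+1$, and is constant for $r\ge K+2$. The function $\Psi_K$ takes values in $[1,2]$ and is non-decreasing and DR-submodular. It depends on $z$ only through $\bar z$, so it satisfies $I_j=0$. Its first and second derivatives are bounded away from zero, except for those involving $r$ when $r>K+1$.

\begin{proof}[Proof of Lemma~\ref{lem:repair}]
Shrinking the box slightly and convolving with a smooth kernel preserves $\mathcal H_\eta$, and it changes values and gradients arbitrarily little. So we may assume that $h$ and $H$ are smooth, with discrepancy at most $2\eta$. Implicit constants below depend on $k,q,K,M$, and on $\lambda$ once it is fixed.

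\emph{From the grid to the diagonal.} On the diagonal, the functions $\partial_{a_j}h$, $\partial_{b_j}h$, $\partial_rh$ and $H-h$ are bounded and non-increasing in $(r,p)$. The oscillation of such a function on a grid cell is its value at the bottom corner minus its value at the top corner. These differences telescope along the all-ones direction, so the oscillation has integral $O(\rho)$.

At the top corner $(r,z)$ of a cell, we have $|I_j|\le2\eta$. By concavity, we also have $(H-h)(r,z)\le\partial_rh(r-\rho,z)+2\eta$. Hence $I_j$ and $(H-h-\partial_rh)^+$ have $L^1$ norm $O(\eta+\rho)$ on the diagonal.

\emph{Smoothing along the diagonal.} Let $\varphi$ be a smooth probability density with compact support in $(0,\lambda)^{k+1}$. For $r\le K-1$, let
\[h_1(r,a,b)=\eta r+\int h\big(r+s_0,\,(1-\lambda)a+s,\,(1-\lambda)b+s\big)\,\varphi(s_0,s)\,ds_0\,ds ,\]
and define $H_1$ from $H$ in the same way. Fix $\lambda$ so small that the integrals differ from $h$ and $H$ by at most $\eps^2/8$. Both $h_1$ and $H_1$ are non-decreasing in $r$.

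Let $I_j^1$ be the function $I_j$ for $h_1$. On the diagonal, it is a rescaled convolution of $I_j$ with $\varphi$, so its $C^2$ norm is $O(\eta+\rho)$. Likewise, $H_1-h_1\le\partial_rh_1+O(\eta+\rho)$ on the diagonal.

\emph{Restoring the conditions.} Let
\[h_2=h_1-\sum_j(a_j-b_j)\,I^1_j(r,\bar z)+c\,(\eta+\rho)\Psi_K .\]
The operator $(1-q_j)\partial_{a_j}-q_j\partial_{b_j}$ maps $a_j-b_j$ to $1$ and annihilates functions of $(r,\bar z)$. So $h_2$ satisfies $I_j=0$. The sum has $C^2$ norm $O(\eta+\rho)$. For a large constant $c$, the function $h_2$ is therefore DR-submodular, and $h_2-h_1$ is non-negative and non-decreasing. Moreover, $D=H_1-h_2$ is non-increasing, is at most $1$, and satisfies $D\le\partial_rh_2$ on the diagonal.

\emph{Extending to all $r$.} Let $\Pi$ be a smooth concave distribution function on $[0,\infty)$ with $\Pi(0)=0$, $\Pi(K-1)=1$ and $\Pi(1)\le2/(K-1)\le\eps^2/2$. Let $X$ have distribution $\Pi$, and put
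\[h_3(r,z)=\E\,h_2(r\wedge X,z)+\Pi(r),\qquad H_3(r,z)=\E\,H_1(r\wedge X,z).\]
These functions are smooth, DR-submodular and independent of $r$ for $r\ge K-1$. Their difference $H_3-h_3$ is non-increasing, and $h_3$ satisfies $I_j=0$. Since $D\le1$, on the diagonal we have
\[H_3-h_3\le(1-\Pi(r))D\le(1-\Pi(r))\,\partial_rh_2\le\partial_rh_3 .\]
So $(h_3,H_3)$ is a test, unless $H_3(0,z^*)=0$. In either case $\chi_0H_3(0,z^*)\le\val(h_3)$. Finally, $H_3(0,z^*)\ge H(0,z^*)-\eps^2/8$, and $\val(h_3)\le\max h+5\eps^2/8+O(\eta+\rho)$. Choosing $\eta$ and $\rho$ small completes the proof.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:flatten}]
Let $h$ and $H$ be independent of $r$ for $r\ge K$. The first step is the smoothing of~\cite{Von13}, applied to balanced functions as in~\cite{CGLSZ26}.

\emph{Symmetrizing near the diagonal.} Let $t=\|a-b\|_2$ and $G(r,z)=h(r,\bar z)-h(r,z)$. Since $I_j=0$, both $G$ and $\nabla G$ vanish on the diagonal. So $G=O(t^2)$ and $\nabla G=O(t)$.

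For small $\lambda>0$, take a smooth $\omega:[0,\infty)\to[0,1]$ that is $1$ near $0$, vanishes for $t\ge\lambda$, and satisfies $|t\omega'|,|t^2\omega''|\le\lambda$. A sufficiently slowly varying cutoff in $\log t$ has these properties. The value and gradient of $\omega(t)G$ are $O(\lambda)$. The Hessian of $h+\omega G$ is a convex combination of the Hessians of $h(r,z)$ and $h(r,\bar z)$, plus a matrix with entries $O(\lambda)$. All derivatives involving $r$ vanish for $r\ge K$.

Hence, for a large constant $c$, the function $h'=h+\omega G+c\lambda\Psi_K$ is non-negative and DR-submodular, and $D=H-h'$ is non-increasing. On the diagonal, $D\le\partial_rh'-\lambda$. Fix $\lambda$ so that $h'\le h+\eps/2$. In some neighborhood of the diagonal, uniform in $r$, we have $h'(r,z)=h'(r,\bar z)$ and $D\le\partial_rh'-\lambda/2$.

\emph{Adding the variable $s$.} Let $\psi$ be a smooth function with $0\le\psi'\le1$, $\psi(x)\ge x$ for all $x$, and $\psi(x)=0$ for $x\le-\lambda/2$. Let $Y=\psi(D-\partial_rh')$. Then $Y\ge0$, and $Y=0$ near the diagonal. The function $\partial_rh'+Y$ is at least $D$. It is non-increasing, because its gradient is a convex combination of the gradients of $\partial_rh'$ and $D$. With $\sigma=\min\{s,\tau\}$, define
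\[
J(s,r,z)=h'(r+\sigma,z)+(s-\sigma)D(r+\sigma,z)+\int_0^\sigma Y(r+x,z)\,dx+c'\tau\,\Psi_{K+2}(r+\sigma,z).
\]
For $s<\tau$, the derivative $\partial_sJ$ equals $\partial_rh'+Y+c'\tau\,\partial_r\Psi_{K+2}$ at $(r+s,z)$. For $s>\tau$, it equals $D(r+\tau,z)$. So $\partial_sJ$ is non-increasing in all variables, including across $s=\tau$.

For fixed $s$, the first two terms of $J$ form a convex combination of $h'$ and $H$. The integral has first and second derivatives $O(\tau)$ in $(r,z)$, and those involving $r$ vanish for $r\ge K+2$. For a large constant $c'$ that does not depend on $\tau$, the function $J$ is therefore DR-submodular and non-decreasing in $r$. It is also non-negative, bounded and Lipschitz.

We have $J(1,0,z^*)\ge(1-\tau)H(0,z^*)$. For $s\le\tau$ and $z$ near the diagonal, $J=(h'+c'\tau\Psi_{K+2})(r+s,\bar z)$. Taking $\tau$ small proves (a) and (b).
\end{proof}

\end{document}
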